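\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=23mm, bottom=23mm, left=22mm, right=22mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{\varepsilon}
\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}

\title{Range Searching and Partial Match in Logarithmic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Partial match and orthogonal range searching are among the oldest problems in the theory of data structures. For $n$ points in dimension $c\log n$ and space $n^{1+\delta}$, the best known query time is $n^{1-\Omega(1/(c\log c))}$, due to Chan, and later approaches also stop at a saving of roughly $1/c$ in the exponent. We break this barrier, obtaining query time $n^{1-\Omega(1/(\sqrt c\log^{3/2}c))}$. The same bound holds for partial match with $c\log n$ wildcards in any dimension. We also answer exact nearest neighbour queries in the Hamming cube in time $n^{1-\Omega(1/(c\log^2c))}$.

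The proof builds on the method of Hunter, Milojevi\'c, Sudakov and Tomon for set disjointness under product distributions. We run their search for separated rectangles only until the two sides are almost separated. We then finish by truncated inclusion--exclusion, whose errors turn out to be rare and easy to list.
\end{abstract}

\maketitle

\section{Introduction}

In a static search problem, one stores a database so that later questions about it can be answered without reading all of it. Formally, a set $P$ of $n$ points is preprocessed into a data structure, which then receives queries one at a time. The resources of interest are the \emph{preprocessing time}, which also bounds the space, and the \emph{query time}. We work in the RAM model, where real coordinates are only compared, and $\log$ denotes the binary logarithm.

A basic example is \emph{orthogonal range counting}, where $P\subset\bR^d$ and the task is to compute $|P\cap Q|$ for an axis-parallel box $Q$. Its Boolean case is the \emph{partial match} problem studied by Rivest \cite{Riv}: here $P\subseteq\{0,1\}^d$, and we look for the points that agree with a pattern in $\{0,1,*\}^d$ outside its wildcards $*$. In particular, this includes asking whether a query set is disjoint from one of $n$ stored subsets of $[d]$, which is known as online orthogonal vectors.

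Range trees \cite{Ben} solve these problems efficiently when $d=o(\log n)$, so the first difficult regime is
\[d=c\log n,\qquad c\text{ large}.\]
Here one hopes for preprocessing time $n^{1+\delta}$, for a small fixed $\delta>0$, and query time $n^{1-\alpha(c)}$. The Strong Exponential Time Hypothesis forces $\alpha(c)\to0$ \cite{Wil}, and the problem is to understand how quickly. Following earlier trade-offs of Charikar, Indyk and Panigrahy \cite{CIP}, Chan \cite{Chan} achieved
\[\alpha(c)=\Omega\Big(\frac1{c\log c}\Big).\]
For Boolean points, Gajulapalli, Golovnev, King and Saraogi \cite{GGKS} matched this deterministically. Andoni, Jiang and Weinstein \cite{AJW} obtained $\alpha(c)=\Omega(1/(c\log^2c))$ for patterns with $c\log n$ wildcards in any dimension, a range in which the structure of Cole, Gottlieb and Lewenstein \cite{CGL} is no faster than a linear scan. To the best of our knowledge, no saving larger than order $1/c$ was known. In contrast, if $n$ queries are given in advance, then fast matrix multiplication achieves a saving of $\Omega(1/\log c)$ \cite{AWY,Chan}.

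There is a reason why $1/c$ keeps appearing. The structure of \cite{AJW} is derived from a communication protocol for disjointness under product distributions. With error $\eps$, this problem has complexity $O(\sqrt{d\log(1/\eps)})$, as shown by Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST}. Roughly speaking, a data structure can afford $O(\log n)$ bits of communication and has to scan an $\eps$-fraction of the points, which leads to $\eps=n^{-\Theta(1/c)}$.

In this paper we show that $1/c$ is nevertheless not the truth. In the following theorems, $\delta>0$ is fixed, the implied constants may depend on it, and $c\geq2$ may grow with $n$.

\begin{theorem}\label{thm:range}
Let $d=c\log n$. A set of $n$ points in $\bR^d$ can be preprocessed in time $d^{O(1)}n^{1+\delta}$ so that the number of points in any axis-parallel box can be computed in expected time
\[d^{O(1)}\,n^{1-\Omega\left(1/(\sqrt c\,\log^{3/2}c)\right)}.\]
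\end{theorem}

The answer is always correct, and the expectation is over the random choices of the algorithm for an arbitrary fixed query, as in \cite{Chan}. The gain over a linear scan exceeds every power of $\log n$ as long as $d\leq(\log n)^{3-\Omega(1)}$, whereas the earlier bounds give no gain beyond $d=\log^2n$. For partial match, only the number of wildcards matters.

\begin{theorem}\label{thm:wild}
Let $w=c\log n$ and let $D$ be arbitrary. A set of $n$ points in $\{0,1\}^D$ can be preprocessed in time $w^{O(1)}(nD+n^{1+\delta})$ so that the number of points matching any pattern with at most $w$ wildcards can be computed in expected time
\[w^{O(1)}\Big(D+n^{1-\Omega\left(1/(\sqrt c\,\log^{3/2}c)\right)}\Big).\]
\end{theorem}

We do not know whether these exponents are optimal, and they remain far from the offline saving $1/\log c$. Part of our argument also applies to exact nearest neighbour search.

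\begin{theorem}\label{thm:hamming}
Let $d=c\log n$. A set of $n$ points in $\{0,1\}^d$ can be preprocessed in time $d^{O(1)}n^{1+\delta}$ so that, with probability at least $1-1/n$, a point at minimum Hamming distance from any given query is found in time
\[d^{O(1)}\,n^{1-\Omega\left(1/(c\log^2c)\right)}.\]
\end{theorem}

Alman and Williams \cite{AW} obtained this saving for a batch of $n$ queries using fast matrix multiplication, and Alman, Chan and Williams \cite{ACW} improved the batch saving to $\Omega(1/(\sqrt c\log^{3/2}c))$. For single queries we know of no previous saving polynomial in $1/c$. The reductions of Chen and Williams \cite{CW} to orthogonal vectors increase $c$ exponentially.

Our starting point is the main lemma of \cite{HMST}. It says that under a product distribution, either disjoint pairs have measure at most $\eps$, or there is a large rectangle whose two sides are separated by a single set $U$, obtained as a union of random samples. The protocol there removes such rectangles one after another. We keep this dichotomy and the removal process, but we allow each side to cross $U$ in $s$ coordinates. For $\eps=2^{-j}$ this costs about $dj/s$ bits, up to logarithmic factors. Inside an almost separated piece, we count by inclusion--exclusion truncated at degree about $\sqrt{sj}$. Balancing the two costs gives $(dj^2)^{1/3}$ in place of $\sqrt{dj}$, and so $j$ can be as large as roughly $\log n/\sqrt c$.

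Several ingredients have predecessors. Shrinking the sets before testing disjointness goes back to Babai, Frankl and Simon \cite{BFS}. A tree that discards points by one random coordinate at a time, with range trees attached, is the basis of Chan's structure \cite{Chan}. A similar balance between branching and polynomial degree appears in the learning algorithms of Klivans and Servedio \cite{KS} and of Diakonikolas, Kane and Ren \cite{DKR}, where exact values are not needed. Here the polynomial is summed over up to $n$ points, so its errors must be found and removed. The main new step, Lemma~\ref{lemma:cancel}, does this by playing the coordinate sampling of Indyk and Motwani \cite{IM} against a pigeonhole filter of the kind used in \cite{AGK}.

\medskip\noindent
\textbf{Paper organization.} Section~\ref{sec:separate} contains the decomposition into almost separated pieces. In Section~\ref{sec:count} we show how to count inside a piece and deduce Theorems~\ref{thm:range} and~\ref{thm:wild}. Theorem~\ref{thm:hamming} is proved in Section~\ref{sec:hamming}.

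\section{Separating the points from the query}\label{sec:separate}

Let $P$ be a set of $n$ points in $\bR^d$, with repetitions allowed, where $d\geq\log n$. We treat two types of queries $Q=Q_1\times\dots\times Q_d$ in parallel, the type being fixed before preprocessing. In a \emph{box}, each $Q_i$ is an interval. In a \emph{grid}, each $Q_i$ is finite and $\sum_i|Q_i|\leq6d$. The set of coordinates \emph{violated} by a point $b$ is
\[V(b)=\{i\in[d]:b_i\notin Q_i\},\]
so our task is to count the points with $V(b)=\varnothing$. Fix an integer $1\leq k\leq d$ and put
\[\Gamma=(ed/k)^k,\qquad \Delta=k^{3/2}/\sqrt d,\qquad s=56\sqrt{kd}.\]
Note that $\Gamma\geq\max(d,2^k)$ and $\Delta\leq k$. Also, for every integer $\ell\geq1$, the number of subsets of $[d]$ of size at most $\ell k$ is at most $(d/k)^{\ell k}(1+k/d)^d\leq\Gamma^\ell$.

\begin{lemma}\label{lemma:separate}
In time $n\Gamma^{O(1)}$ one can build a randomized data structure storing $\Gamma^{O(1)}$ subsets of $P$, called pieces, and for each piece $C$ and each $b\in C$ a set $I_C(b)\subseteq[d]$ of size at most $s$, with the following property. Given a query $Q$, it finds in time $d^{O(1)}$ at most $k$ pieces $C_1,\dots,C_h$, sets $J_1,\dots,J_h\subseteq[d]$ of size at most $s$, and a stored set $R\subseteq P$, such that
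\begin{enumerate}[label=\textup{(\roman*)}]
\item $C_1,\dots,C_h,R$ are pairwise disjoint and cover $P\cap Q$;
\item $V(b)\subseteq I_{C_t}(b)\cup J_t$ for all $t\leq h$ and $b\in C_t$;
\item $\bE|R|\leq d+2ne^{-\Delta/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The idea is that at every moment, either half of the remaining points form a piece, or a random coordinate has a good chance of ruling out many points. The process is short, so it has few possible outcomes and all of them can be stored.

Let $u=\lceil\sqrt{d/k}\rceil$, so that $\sqrt{kd}/2\leq d/u\leq\sqrt{kd}$. Consider a set $X\subseteq P$ with $|X|\geq u$. For each $i\in[d]$, sort $X$ by the $i$-th coordinate, breaking ties by index, and cut it into $u$ consecutive \emph{$i$-blocks} of sizes as equal as possible. Each block has between $|X|/(2u)$ and $2|X|/u$ points. If the queries are boxes, call an $i$-block \emph{risky} if it is the first or the last one. If they are grids, call it risky if the $i$-th coordinate is not constant on it. For $b\in X$, let $I(b)$ be the set of those $i$ for which the $i$-block of $b$ is risky, and define the piece
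\[C(X)=\{b\in X:|I(b)|\leq s\},\]
equipped with the sets $I(b)$. None of this depends on the query.

Given $Q$, call an $i$-block \emph{dead} if all of its points violate $i$, and let $J$ be the set of coordinates that have a dead block. Using binary search, all dead blocks can be identified in time $d^{O(1)}$. (If the points are sets and $Q$ asks for disjointness from a set $A$, then $J$ is essentially $A\cap U$, where $U$ consists of the elements of frequency at least $1/u$. This $U$ takes the place of the union of random samples in \cite{HMST}.)

First, we show that
\begin{equation}\label{eq:separate}
V(b)\subseteq I(b)\cup J\ \text{ for all }b\in X,\qquad\text{and}\qquad |C(X)|\geq|X|/2\ \text{ if }|J|\leq4d/u.
\end{equation}
Fix $i\notin J$, so that every $i$-block contains a point with $b_i\in Q_i$. If $Q_i$ is an interval, then the blocks strictly between the first and the last contain no point violating $i$. If $Q_i$ is finite, the same holds for every block on which the $i$-th coordinate is constant. This proves the inclusion.

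Moreover, a box has at most two risky $i$-blocks. For a grid, every risky $i$-block contains a value from $Q_i$, and each value occurs in at most two non-constant blocks, so there are at most $2|Q_i|$ risky $i$-blocks. In both cases, the coordinates outside $J$ have at most $12d$ risky blocks in total. Hence, if $|J|\leq4d/u$, the average of $|I(b)|$ over $X$ is at most
\[12d\cdot\frac2u+|J|\leq\frac{28d}u\leq\frac s2,\]
and Markov's inequality gives the second part of \eqref{eq:separate}.

Next, we describe the process. During preprocessing, choose $\xi_1,\dots,\xi_d\in[d]$ independently and uniformly. Given $Q$, start with $X=P$ and do the following at times $\tau=1,\dots,d$, where $J$ refers to the current set $X$.
\begin{itemize}
\item If $|J|\leq4d/u$, output the pair $(C(X),J)$ and remove $C(X)$ from $X$.
\item If $|J|>4d/u$ and $\xi_\tau\in J$, remove the first dead $\xi_\tau$-block from $X$.
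\item Otherwise, leave $X$ unchanged.
\end{itemize}
Call a step of the first two kinds \emph{active}. We stop as soon as $|X|<u$, or $k$ active steps have been made, or time runs out, and we let $R$ be the final set $X$. Dead blocks contain no point of $Q$, so (i) holds, and (ii) follows from \eqref{eq:separate}.

Each active step removes at least a $1/(2u)$-fraction of $X$. Thus, after $k$ of them, at most $ne^{-k/(2u)}\leq ne^{-\Delta/4}$ points remain. If $u\leq4$, then every step is active. Otherwise, each step is active with probability at least $4/u$, conditionally on the past. A binomial variable with parameters $d$ and $4/u$ has mean at least $2k$, so by Chernoff's inequality, time runs out first with probability at most $e^{-k/4}\leq e^{-\Delta/4}$. Since $u\leq d$, this proves (iii).

Finally, given $\xi_1,\dots,\xi_d$, the current set is determined by the times of the active steps and by which of the $u+1$ possible sets was removed at each of them. There are at most $\Gamma(u+1)^k=\Gamma^{O(1)}$ such histories. For each of them we store $X$, its blocks, the piece $C(X)$ and pointers to the possible next histories. A query then only needs to identify dead blocks and follow pointers.
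\end{proof}

\section{Range Counting and Partial Match}\label{sec:count}

In this section we count the points of a piece that lie in $Q$. Conditions on a few coordinates are handled by range trees \cite{Ben}. Since the dimension is not constant, we include the analysis.

\begin{lemma}\label{lemma:tree}
A set of at most $n$ points in $\bR^d$ can be preprocessed in time $n\Gamma^{O(1)}$ so that the following holds. Given a query $Q$ and sets $L,T\subseteq[d]$ with $|L|+|T|\leq3k$, the points with $V(b)\cap L=\varnothing$ and $T\subseteq V(b)$ can be counted in time $\Gamma^{O(1)}$, and listed in additional constant time per point.
\end{lemma}

\begin{proof}
We may assume that $L$ and $T$ are disjoint and that $\ell=|L|+|T|\geq1$. The conditions describe a disjoint union of boxes in the coordinates $L\cup T$. If $Q$ is a box, there are at most $2^{3k}$ of them. If $Q$ is a grid, there are at most $\prod_{i\in L\cup T}(|Q_i|+1)\leq(7d/\ell)^\ell=\Gamma^{O(1)}$, by the AM--GM inequality. Each such box is given by two one-sided inequalities per coordinate, and there are at most $\Gamma^3$ choices for $L\cup T$. So it suffices to fix a list of at most $6k$ coordinates, with repetitions, and handle one inequality for each entry of the list.

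Build a tree whose nodes store a set of points and a list. If the set has at least two points and the list is non-empty, split the set into two halves according to the first listed coordinate. Create four children: each half with the same list, and each half with the first entry dropped. The tree has depth at most $\lceil\log n\rceil\leq d$, and at most $6k$ entries are dropped along any path. Therefore each point lies in at most $(d+1)\Gamma^6$ nodes.

At query time, one of the two halves either satisfies the first inequality entirely or fails it entirely. In the former case we visit this half with the first entry dropped, and in the latter we ignore it. The other half is visited with the full list. A visited node is determined by its depth and the levels at which entries were dropped, so at most $(d+1)\Gamma^6$ nodes are visited. At a leaf we either test a single point or accept the whole stored set.
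\end{proof}

\begin{lemma}\label{lemma:cancel}
Let $C$ be a set of at most $n$ points, and for each $b\in C$ let $I(b)\subseteq[d]$ have size at most $s$. In time $n\Gamma^{O(1)}$ one can build a randomized data structure with the following property. Given a query $Q$ and a set $J\subseteq[d]$ of size at most $s$ such that $V(b)\subseteq I(b)\cup J$ for all $b\in C$, it computes $|C\cap Q|$ in expected time
\[\Gamma^{O(1)}+d^{O(1)}|C|\,2^{-\Omega(\Delta)}.\]
\end{lemma}

\begin{proof}
Truncated inclusion--exclusion is wrong only on the points that violate more than $k$ coordinates. A random filter discards most of these points, and we show that the rest can be listed with few repetitions and few false alarms.

\medskip\noindent
\textbf{The filter.} Let $m=\lceil6s/k\rceil$, and form $S\subseteq[d]$ by taking each coordinate independently with probability $1/m$. A fixed set of size at most $s$ meets $S$ in at most $k/6$ elements on average, and hence in more than $k$ elements with probability at most $2^{-k}$. For each $K\subseteq S$ with $|K|\leq k$, apply Lemma~\ref{lemma:tree} to
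\[C_K=\{b\in C:I(b)\cap S=K\}.\]
The points that lie in no $C_K$ are tested directly at query time. If $|J\cap S|>k$, we test all of $C$ directly. These two exceptions cost $d^{O(1)}|C|2^{-k}$ in expectation, so assume from now on that $|J\cap S|\leq k$.

Call a point $b\in\bigcup_KC_K$ a \emph{survivor} if $V(b)\cap S=\varnothing$. Every point of $\bigcup_KC_K$ that lies in $Q$ is a survivor. Since $V(b)\subseteq I(b)\cup J$, a point of $C_K$ survives exactly when it violates no coordinate in $K\cup(J\cap S)$, and this set has size at most $2k$. For $|T|\leq k$, let $N(T)$ be the set of survivors with $T\subseteq V(b)$. Applying Lemma~\ref{lemma:tree} for each $K$, we can compute $|N(T)|$ in time $\Gamma^{O(1)}$, and list $N(T)$ in additional constant time per point.

\medskip\noindent
\textbf{Cancellation.} Let $F(t)=\sum_{i=0}^k(-1)^i\binom ti$. Then $F(0)=1$ and $F(t)=0$ for $1\leq t\leq k$. By double counting,
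\begin{equation}\label{eq:cancel}
\sum_{|T|\leq k}(-1)^{|T|}|N(T)|=\sum_{b\text{ survivor}}F(|V(b)|).
\end{equation}
The left-hand side can be computed in time $\Gamma^{O(1)}$. The right-hand side is the number of survivors in $Q$ plus the contributions of the survivors with $|V(b)|>k$. It remains to find these points and subtract their contributions.

\medskip\noindent
\textbf{Listing the errors.} Colour $[d]$ uniformly at random with $2m$ colours, independently of $S$, and put $j=\lfloor k/(2m)\rfloor$. For every monochromatic set $T$ of size $j$, list $N(T)$. If $|V(b)|>k\geq2mj$, then $V(b)$ contains a monochromatic set of size $j$. Hence every survivor that we need is listed. After removing repetitions, we compute $V(b)$ for each listed point and correct \eqref{eq:cancel}, which gives the exact answer.

To bound the total length of the lists, fix $b\in C$ and let $t=|V(b)|$. The point $b$ survives with probability at most $(1-1/m)^t$. Independently of this, $V(b)$ contains at most $2m\binom tj(2m)^{-j}$ monochromatic $j$-sets in expectation. So the expected number of times $b$ is listed is at most
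\[2m\,2^{-j}\cdot\binom tj\Big(\frac1m\Big)^j\Big(1-\frac1m\Big)^{t}\leq2m\,2^{-j},\]
because the expression after the dot is at most a binomial probability. Note that this bound does not depend on $t$. Since $m\leq7s/k$, we have $m=O(d)$ and $j\geq k^2/(14s)-1=\Delta/784-1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}.]
We prove the bound for grids as well as boxes. Build the structure of Lemma~\ref{lemma:separate}, and apply Lemma~\ref{lemma:cancel} to every piece, with fresh randomness. This takes time $n\Gamma^{O(1)}$. Given $Q$, find $C_1,\dots,C_h$ and $R$, compute each $|C_t\cap Q|$ by Lemma~\ref{lemma:cancel}, and test the points of $R$ directly. These sets are disjoint and cover $P\cap Q$, so the answer is correct and the expected query time is
\[\Gamma^{O(1)}+d^{O(1)}n\,2^{-\Omega(\Delta)}.\]

It remains to choose $k$. For a small constant $\gamma>0$, let
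\begin{equation}\label{eq:k}
k=\max\Big(1,\Big\lfloor\frac{\gamma\log n}{\log c}\Big\rfloor\Big).
\end{equation}
Then $k\geq\gamma\log n/(2\log c)$, and so $ed/k\leq2ec\log c/\gamma\leq c^{O(\log(1/\gamma))}$. Thus either $\Gamma=ed$ or $\Gamma\leq n^{O(\gamma\log(1/\gamma))}$, with an absolute implied constant. If $\gamma$ is small enough in terms of $\delta$, all the factors $\Gamma^{O(1)}$ above are at most $d^{O(1)}n^{\min(\delta,1/2)}$. Finally,
\[\Delta=\frac{k^{3/2}}{\sqrt{c\log n}}=\Omega\Big(\frac{\log n}{\sqrt c\,\log^{3/2}c}\Big),\]
which gives the stated query time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}.]
Set $d=w$, and assign each of the $D$ positions independently to one of $d$ buckets, uniformly at random. For each bucket, sort the distinct restrictions of the points of $P$ to it. Replace every point by the vector of the $d$ ranks of its restrictions, and preprocess these vectors for grid queries as in the previous proof. We build $\lceil\log n\rceil$ independent copies of this structure.

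Given a pattern, let $w_i$ be the number of its wildcards in bucket $i$, and let $Q_i$ be the set of ranks of the restrictions that match the pattern on this bucket. A point matches the pattern exactly when its vector lies in $Q=Q_1\times\dots\times Q_d$. Furthermore, $|Q_i|\leq2^{w_i}$ and
\[\bE\Big[\sum_{i=1}^d2^{w_i}\Big]\leq d\Big(1+\frac1d\Big)^w<3d.\]
Hence each copy satisfies $\sum_i2^{w_i}\leq6d$ with probability at least $1/2$. We use the first copy that does. For this copy $Q$ is a grid, and it can be computed in time $w^{O(1)}D$ by at most $6d$ binary searches. With probability at most $1/n$ there is no such copy, and then we scan $P$, which adds $O(D)$ to the expected time.
\end{proof}

\section{Nearest Neighbours in Hamming Space}\label{sec:hamming}

We now apply the same cancellation to exact nearest neighbours. Coordinate sampling filters out the points that are much farther from the query than the nearest one. The difficulty lies in the points that are only slightly farther, and these can be cancelled by a polynomial. No decomposition of $P$ is needed.

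\begin{proof}[Proof of Theorem~\ref{thm:hamming}.]
Choose $k$ as in \eqref{eq:k}. Append $0^d0^d$ to every point and $0^d1^d$ to the query $a$, and write $d$ for the new dimension. This adds the same amount to all distances. Now $k\leq d/3$, and the distance $t(b)$ from $a$ to any point $b$ lies in $[d/3,2d/3]$.

For every set of at most $3k$ coordinates and every $0/1$ pattern on it, store the sorted list of indices of the points with this pattern. This takes time $n\Gamma^{O(1)}$. Given $S,T\subseteq[d]$ with $|S|+|T|\leq3k$, we can then locate in time $d^{O(1)}$ the list of points that agree with $a$ throughout $S$ and disagree with $a$ throughout $T$. We can also count those among them whose indices lie in a given interval.

Let $r^*=\min_bt(b)$. We run rounds $r=d/3,d/3+1,\dots,2d/3$, until some round finds a point at distance exactly $r$. In round $r$, put $\rho=r/d$ and $\ell=\lfloor k\rho/(1-\rho)\rfloor$, so that $k/2-1\leq\ell\leq2k$. The round consists of $A=\lceil3(1-\rho)^{-k}\rceil$ independent trials, each with three steps.
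\begin{enumerate}
\item Sample $k$ coordinates with replacement, forming a set $S$. The \emph{survivors} are the points that agree with $a$ on $S$.
\item Sample $B=\lceil3d(\rho+k/d)^{-\ell}\rceil$ independent sequences of $\ell$ coordinates with replacement. For each sequence, list the survivors that disagree with $a$ on all of its coordinates.
\item Let $G(t)=\prod_{i=1}^k(r+i-t)$, and write $G(t)=\sum_{i=0}^kg_i\binom ti$ with integers $g_i$. Compute
\[Z=\sum_{|T|\leq k}g_{|T|}\,|N(T)|-\sum_{\substack{b\text{ listed}\\ t(b)>r+k}}G(t(b)),\]
where $N(T)$ is the set of survivors that disagree with $a$ throughout $T$, and each listed point is counted once.
\end{enumerate}
The quantity $Z$ is a sum of contributions of individual points, and it can be computed in the same way for any interval of indices. If $Z\neq0$, we find a point with a non-zero contribution by repeated halving, and output it if its distance is $r$. In particular, no round with $r<r^*$ outputs a point.

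First, we show that round $r=r^*$ is likely to succeed. A fixed nearest point survives a trial with probability $(1-\rho)^k$, so it survives some trial with probability at least $1-e^{-3}$. Consider the first such trial. A survivor with $t(b)>r+k$ is missed in step (2) with probability at most $\exp(-B(\rho+k/d)^\ell)\leq e^{-3d}$. As $n\leq2^d$, all of them are listed with probability at least $1-e^{-2d}$. The first sum in step (3) equals the sum of $G(t(b))$ over all survivors, while $G(r)=k!$ and $G$ vanishes at $r+1,\dots,r+k$. So in this case the survivors at distance $r$ contribute $k!$ each, all other points contribute zero, and a nearest point is found.

Next, we bound the expected time of a round with $r\leq r^*$. Since $AB=\Gamma^{O(1)}$, this time is at most $\Gamma^{O(1)}$ plus $d^{O(1)}$ times the total length of the lists. Fix a point $b$ and let $x=t(b)/d\geq\rho$. The expected number of times $b$ is listed in the round is $AB(1-x)^kx^\ell$. The function $(1-x)^kx^\ell$ is decreasing on $[\ell/(k+\ell),1]$, and $\ell/(k+\ell)\leq\rho$. Using also $\rho+k/d\leq1$, we get
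\[AB(1-x)^kx^\ell\leq AB(1-\rho)^k\rho^\ell\leq16d\Big(\frac{\rho}{\rho+k/d}\Big)^{\ell}\leq16d\Big(1+\frac kd\Big)^{-\ell}\leq32d\cdot2^{-k^2/(2d)}.\]
Therefore the rounds up to $r^*$ take expected time at most
\[\mathcal T=\Gamma^{O(1)}+d^{O(1)}n\,2^{-k^2/(2d)}.\]

Stop the algorithm after time $10\mathcal T$. By Markov's inequality, it finds a nearest point with probability at least $1-1/10-e^{-3}-e^{-2d}>1/2$. Repeating it $\lceil\log n\rceil$ times and returning the closest point found, we fail with probability at most $1/n$. As in the proof of Theorem~\ref{thm:range}, the factors $\Gamma^{O(1)}$ are at most $d^{O(1)}n^{\min(\delta,1/2)}$ when $\gamma$ is small enough. Since $k^2/d=\Omega(\log n/(c\log^2c))$, the theorem follows.
\end{proof}

\begin{thebibliography}{HMST26}

\bibitem[ACW16]{ACW} J. Alman, T. M. Chan and R. Williams, \emph{Polynomial representations of threshold functions and algorithmic applications}, FOCS 2016.

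\bibitem[AGK06]{AGK} A. Arasu, V. Ganti and R. Kaushik, \emph{Efficient exact set-similarity joins}, VLDB 2006.

\bibitem[AJW25]{AJW} A. Andoni, S. Jiang and O. Weinstein, \emph{A framework for building data structures from communication protocols}, STOC 2025.

\bibitem[AW15]{AW} J. Alman and R. Williams, \emph{Probabilistic polynomials and Hamming nearest neighbors}, FOCS 2015.

\bibitem[AWY15]{AWY} A. Abboud, R. Williams and H. Yu, \emph{More applications of the polynomial method to algorithm design}, SODA 2015.

\bibitem[Ben80]{Ben} J. L. Bentley, \emph{Multidimensional divide-and-conquer}, Commun. ACM 23 (1980).

\bibitem[BFS86]{BFS} L. Babai, P. Frankl and J. Simon, \emph{Complexity classes in communication complexity theory}, FOCS 1986.

\bibitem[CGL04]{CGL} R. Cole, L.-A. Gottlieb and M. Lewenstein, \emph{Dictionary matching and indexing with errors and don't cares}, STOC 2004.

\bibitem[Cha17]{Chan} T. M. Chan, \emph{Orthogonal range searching in moderate dimensions: k-d trees and range trees strike back}, SoCG 2017.

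\bibitem[CIP02]{CIP} M. Charikar, P. Indyk and R. Panigrahy, \emph{New algorithms for subset query, partial match, orthogonal range searching, and related problems}, ICALP 2002.

\bibitem[CW19]{CW} L. Chen and R. Williams, \emph{An equivalence class for orthogonal vectors}, SODA 2019.

\bibitem[DKR25]{DKR} I. Diakonikolas, D. M. Kane and L. Ren, \emph{Faster algorithms for agnostically learning disjunctions and their implications}, COLT 2025.

\bibitem[GGKS26]{GGKS} K. Gajulapalli, A. Golovnev, S. King and S. Saraogi, \emph{Online orthogonal vectors revisited}, SODA 2026.

\bibitem[HMST26]{HMST} Z. Hunter, A. Milojevi\'c, B. Sudakov and I. Tomon, \emph{Communication complexity of disjointness under product distributions}, arXiv preprint, March 2026.

\bibitem[IM98]{IM} P. Indyk and R. Motwani, \emph{Approximate nearest neighbors: towards removing the curse of dimensionality}, STOC 1998.

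\bibitem[KS04]{KS} A. R. Klivans and R. A. Servedio, \emph{Learning DNF in time $2^{\tilde O(n^{1/3})}$}, J. Comput. System Sci. 68 (2004).

\bibitem[Riv76]{Riv} R. L. Rivest, \emph{Partial-match retrieval algorithms}, SIAM J. Comput. 5 (1976).

\bibitem[Wil05]{Wil} R. Williams, \emph{A new algorithm for optimal 2-constraint satisfaction and its implications}, Theoret. Comput. Sci. 348 (2005).

\end{thebibliography}

\end{document}
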